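\documentclass[leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\def\R{\mathbb R}
\def\Y{\mathbb Y}
\def\T{\mathbb T}
\def\bC{\mathbf C}
\def\e{\epsilon}
\def\dist{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\begin{document}

\centerline{\Large\textbf{Global regularity for immiscible fluids in $\R^3$:}}
\smallskip
\centerline{\Large\textbf{the sharp range of surface tensions and counterexamples}}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\large\textbf{Abstract.}}
\bigskip

Every global soap film in $\R^3$ is a plane, a $\Y$ set or a $\T$ set. We determine how far this Bernstein theorem extends to minimal partitions whose interfaces have different surface tensions. Let $\kappa$ be the ratio of the largest tension to the smallest. If $\kappa<\sqrt{12/7}$, then for any number of fluids every non-constant global minimizer is a planar, $\Y$ or $\T$ cone. The constant is sharp: for every larger ratio there are global minimizers with curved interfaces, and with five fluids they occur for an open set of tensions. We also find all minimal cones for $\kappa<\sqrt2$.

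\setcounter{section}{-1}
\section{Introduction}

A Bernstein problem asks whether the global minimizers of a geometric functional are cones. For two-dimensional soap films in $\R^3$ the minimal cones are the planes, the $\Y$ sets and the $\T$ sets \cite{Ta}, and the answer is now known to be positive. Morgan \cite{Mo} proved this for size-minimizing currents, and David \cite{Da} for Mumford--Shah minimal sets. For Almgren minimal sets the difficulty was to find a $\T$ point in a set that is close to a $\T$. Liang \cite{Li} showed that a counterexample would have knotted $\Y$ curves, and Caselli and Lihn \cite{CL} recently excluded that case as well. Wang \cite{Wa} proved that orientable stable films with quadratic area growth are flat.

In all these results every sheet costs the same per unit area. We study the same question for immiscible fluids \cite{LM,Wh96}, where the cost of a sheet depends on the two fluids that it separates. This Bernstein problem was considered by Alikakos \cite{Al}, who treated three fluids.

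Fix $N\ge2$ and surface tensions $\sigma_{ij}=\sigma_{ji}>0$ for $1\le i\ne j\le N$, and put $\sigma_{ii}=0$. We normalize the smallest tension to be $1$ and call the largest one $\kappa$.

\begin{defn}[Minimal partitions]
A partition of an open set $U\subset\R^3$ is a map $u:U\to\{1,\dots,N\}$ whose level sets $E_i$ have locally finite perimeter. Its energy is the measure
$$\mu_u=\sum_{i<j}\sigma_{ij}\,H^2|_{\partial^*E_i\cap\partial^*E_j}.$$
It is minimal in $U$ if $\mu_u(B)\le\mu_w(B)$ for every ball $B\Subset U$ and every partition $w$ with $\{u\ne w\}\Subset B$. A global minimizer is a minimal partition of $\R^3$.
\end{defn}

The cones that occur are described by convex polytopes.

\begin{defn}[Dual cones]
Let $K$ be a convex polytope with vertices $v_i$. Suppose that a fluid is assigned to each vertex, and that the length of each edge is the tension between the fluids at its ends. The cone dual to $K$ is the partition that puts the fluid of $v_i$ where $v_i\cdot x$ is largest.

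It is called a planar, $\Y$ or $\T$ cone when $K$ is a segment, a triangle or a tetrahedron. It is called a prism cone when $K$ is a triangular bipyramid, that is, the convex hull of a triangle and of two apexes joined by a segment that crosses the interior of the triangle.
\end{defn}

Our first result is the analogue of Taylor's list.

\begin{thm}\label{cones}
Let $\kappa<\sqrt2$. The non-constant minimal cones in $\R^3$ are exactly the planar, $\Y$ and $\T$ cones, and the prism cones for which the distance between the apexes is at most the tension between their fluids. Such a prism cone can exist only if $\kappa\ge\sqrt{12/7}$.
\end{thm}

The main results are the following two.

\begin{thm}\label{bern}
Let $\kappa<\sqrt{12/7}$, and let $N$ be arbitrary. Then every non-constant global minimizer in $\R^3$ is a translate of a planar, $\Y$ or $\T$ cone.
\end{thm}

\begin{thm}\label{counter}
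For every $\kappa>\sqrt{12/7}$ there are tensions of ratio $\kappa$, satisfying the strict triangle inequality, and a global minimizer in $\R^3$ that has a non-planar sheet. For $\kappa<\sqrt2$ five fluids suffice, and such minimizers exist for all nearby tensions too.
\end{thm}

At $\kappa=\sqrt{12/7}$ there are already polyhedral global minimizers that are not cones (Remark \ref{critical}). So the Bernstein theorem holds for all tensions of ratio at most $\kappa$ if and only if $\kappa<\sqrt{12/7}\approx1.309$. Recall that with two fluids a curved global minimizer exists only in $\R^8$ and above.

Part I contains the proofs of Theorems \ref{cones} and \ref{bern}. With unequal tensions there is no finite list of geodesic nets to examine. Instead we compare every cone with one competitor, the farthest-point Voronoi diagram of its polytope. The constant $\sqrt{12/7}$ then appears as Sch\"utte's \cite{Sc} least ratio of the largest to the smallest distance among five points of $\R^3$.

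Part II contains the counterexample. We push the two apex fluids of a prism cone towards each other, minimize, and blow up. The general plan of perturbing boundary data and blowing up is that of Hardt and Simon \cite{HS}. Here there is no maximum principle, and pulling the two fluids apart produces flat minimizers. The main point is therefore to show that the direction of the push is preserved down to the scale of the blow-up.

\medskip
\noindent\textbf{Some useful notation}

$B(x,r)$ is an open ball, $B_r=B(0,r)$, and $|F|$ is the volume of $F$;

$M$ is the support of $\mu_u$, and the chambers are the components of its complement;

a point of $M$ is regular if $M$ is a smooth surface near it, and the sheets are the components of the regular set;

$\nu_{ij}$ is the unit normal of $\partial^*E_i\cap\partial^*E_j$ that points into $E_j$;

$\theta(x,r)=\mu_u(B(x,r))/\pi r^2$;

partitions converge in the sense of $L^1_{loc}$.

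\part{Minimal cones and global minimizers for nearby tensions}

\section{Introduction}

From now on $\kappa<\sqrt2$, so the tensions satisfy the strict triangle inequality. We use the following standard facts; see \cite{AB,Wh96,Le} and \cite[Section 4]{Al}, and \cite{Si83} for stationary varifolds.

The energy is lower semicontinuous. A sequence of minimal partitions has a subsequence that converges to a minimal partition. The energies then converge as measures, and the sets $M$ converge locally in Hausdorff distance.

The weighted varifold of a minimal partition is stationary. Hence $\theta(x,r)$ is nondecreasing in $r$, and it is constant only if $u$ is a cone centered at $x$. It is bounded, so tangent cones and blow-in limits (limits of $u(r\,\cdot)$ as $r\to\infty$) exist and are minimal cones. The tangent cones of a minimal cone at a point $y\ne0$ are invariant along $\R y$. The density at $y$ is at most the density at $0$, with equality only if the cone itself is invariant along $\R y$.

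This section collects four simple tools. The first one is Leonardi's infiltration lemma \cite{Le} when $m=2$.

\begin{lem}\label{infil}
Let $S$ be a set of $m$ fluids, where $m\le3$, or $m=4$ and $\kappa<4/3$. There is $\e>0$ such that if $u$ is minimal in $B(x,r)$ and $|\{u\notin S\}\cap B(x,r)|\le\e r^3$, then $u\in S$ almost everywhere in $B(x,r/2)$.
\end{lem}

\begin{proof}
Put $F=\{u\notin S\}$ and $V(s)=|F\cap B(x,s)|$. For each $j\in S$, replace $u$ by $j$ on $F\cap B(x,s)$, and average the $m$ comparisons. An interface between $F$ and a fluid of $S$ had tension at least $1$, and now has average tension at most $(1-1/m)\kappa<1$. Hence $c\,H^2(\partial^*F\cap B(x,s))\le\kappa V'(s)$ for almost every $s$, with $c>0$. The isoperimetric inequality gives $V^{2/3}\le CV'$. So $V(r/2)>0$ implies $V(r)>\e r^3$.
\end{proof}

Near a point with a planar tangent cone only two fluids are present. There $M$ is an area-minimizing boundary, so the point is regular. For the same reason, minimal partitions converge smoothly near the regular points of their limit.

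The second tool is the paired calibration of Lawlor and Morgan \cite{LM}. Given a point $v_i\in\R^3$ for each $i$, set
\begin{equation}\label{deficit}
D_u=\sum_{i<j}\big(\sigma_{ij}-(v_j-v_i)\cdot\nu_{ij}\big)\,H^2|_{\partial^*E_i\cap\partial^*E_j}.
\end{equation}
By the divergence theorem, $\mu_u(B)-D_u(B)$ depends only on the values of $u$ near $\partial B$. Thus $\mu$ may be replaced by $D$ in every comparison. In particular $u$ is minimal if $D_u=0$ and $|v_i-v_j|\le\sigma_{ij}$ for all $i,j$.

This shows that the cones listed in Theorem \ref{cones} are minimal. Indeed their polytopes have diameter at most $\kappa$, so by Jung's theorem
\begin{equation}\label{jung}
K\mbox{ lies in a closed ball of radius }\sqrt{3/8}\,\kappa<1.
\end{equation}
For the fluids that do not appear in the cone, we take $v_i$ to be the center of this ball.

\begin{lem}\label{books}
A non-constant minimal cone that is invariant along a line is a planar or a $\Y$ cone.
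\end{lem}

\begin{proof}
The cross-section is a minimal cone in $\R^2$, with finitely many rays. If there are four or more, two consecutive rays have unit directions $\tau_1,\tau_2$ with $\tau_1\cdot\tau_2\ge0$. Let $j$ be the fluid between them, and $i,k$ the fluids on their other sides. The vector $f=\sigma_{ij}\tau_1+\sigma_{jk}\tau_2$ has length at least $\sqrt2$. Replace $[0,\tau_1]\cup[0,\tau_2]$ by the segments joining $\e f/|f|$ to $0,\tau_1,\tau_2$. The energy changes by $\e(\sigma_{ik}-|f|)+O(\e^2)<0$. So there are two or three rays, and stationarity determines their angles.
\end{proof}

\begin{lem}\label{sperner}
Let $\bC$ be dual to a simplex $K$ whose set of fluids is $S$, and let $V$ be the linear space parallel to $K$. Let $u_k\to\bC$ be minimal in $B_3$. For $k$ large and every $z\in V^\perp\cap B_1$, there is a point of $(z+V)\cap\overline B(z,1)$ in every neighborhood of which $u_k$ takes all the values of $S$ on sets of positive volume.
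\end{lem}

\begin{proof}
Translate $K$ so that $0$ is in its relative interior. Let $F_i$ be the closed support of the fluid $i$ in $u_k$. By Lemma \ref{infil}, on the boundary of $\Delta=(z+V)\cap\overline B(z,1)$ the set $F_i$ stays close to the chamber $i$ of $\bC$. We only use the lemma when Lemma \ref{infil} applies to $S$, and we assume this. Then the $F_i$, $i\in S$, cover $\Delta$.

Suppose that they have no common point in $\Delta$. Take a partition of unity $\psi_i$ subordinate to small neighborhoods of the $F_i$, still with no common point. Then $G=\sum\psi_iv_i$ maps $\Delta$ into the relative boundary of $K$, so $G$ does not vanish. But $G(x)\cdot(x-z)>0$ on the boundary of $\Delta$, which contradicts Brouwer's theorem.
\end{proof}

\section{Regularity near a $\Y$ cone}

For equal tensions the next result is due to Taylor \cite{Ta}; see also Simon \cite{Si93}, and White \cite{Wh86} for singular sets of immiscible fluids. We include a proof that covers our weights. It uses the scaling method of \cite{Si97}.

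\begin{pro}\label{Yreg}
Let $u_k$ be minimal in $B_8$ and converge to a $\Y$ cone. For $k$ large, in $B_{1/2}$ the set $M$ of $u_k$ consists of three $C^{1,1/2}$ surfaces bounded by a common $C^{1,1/2}$ curve. They converge to the three half planes in $C^1$, up to the boundary.
\end{pro}

\begin{proof}
\emph{Step 1: closeness at all scales.} By Lemma \ref{infil}, only three fluids are present in $B_4$. Write $M_1,M_2,M_3$ for the closures of the three interfaces, oriented cyclically by a unit normal $n$. Write $\sigma_j$ for the tension of $M_j$, and $\Gamma$ for the singular set. Put $\theta_Y=\frac12\sum\sigma_j$.

Consider a non-planar minimal cone made of these fluids. It has a singular point $y\ne0$, because two great circles always meet. By Lemma \ref{books} its density at $y$ is $\theta_Y$. So its density at $0$ is at least $\theta_Y$, with equality only for a $\Y$ cone.

Hence $\theta_Y\le\theta(x,r)\le\theta(x,1)\le\theta_Y+o(1)$ for $x\in\Gamma\cap B_2$ and $r\le1$. By compactness, $u_k(x+r\,\cdot)$ is close to a $\Y$ cone, uniformly in such $x$ and $r$, as $k\to\infty$. The approximation is smooth away from the spine. By Lemma \ref{sperner}, the rescaled $\Gamma$ is close to the spine in Hausdorff distance.

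Call a triple $\nu=(\nu_1,\nu_2,\nu_3)$ of unit vectors balanced if $\sum\sigma_j\nu_j=0$. Any two balanced triples differ by a rotation. For $x\in\Gamma$ set
$$\beta(x,r)=\min_{\nu\ \mathrm{balanced}}\ \max_j\ \sup_{y\in M_j\cap B(x,r)}\frac{|(y-x)\cdot\nu_j|}{r}.$$
Then $\beta\to0$ uniformly as $k\to\infty$. Let $\nu(x,r)$ be a minimizing triple, with the sign that agrees with $n$. The interior estimates for minimal graphs give
\begin{equation}\label{tilt}
|n(y)-\nu_j(x,r)|\le C\beta(x,r)\quad\mbox{if }y\in M_j\cap B(x,r/2),\ \dist(y,\Gamma)\ge r/100.
\end{equation}
Consequently, if $x'\in\Gamma\cap B(x,r/4)$ and $r/8\le r'\le r/2$, then
\begin{equation}\label{chain}
|\nu(x,r)-\nu(x',r')|\le C\beta(x,r)+C\beta(x',r').
\end{equation}

\emph{Step 2: decay.} For $\delta>0$ put $w(t)=\max(t^{1/2},\delta t^{-1/2})$ and
$$S=\sup\Big\{\frac{\beta(x,r)}{w(r/(1-|x|))}\ :\ x\in\Gamma\cap B_1,\ 0<r\le1-|x|\Big\}<\infty.$$
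We claim that $S$ is bounded independently of $\delta$ and of $k$ large.

Otherwise take a sequence with $k\to\infty$ and $S\to\infty$, and a ball that realizes at least half of $S$. For this ball $r/(1-|x|)\to0$. Rescale it to $B_1$, and rotate so that $\nu(0,1)$ is a fixed triple $\nu$. With $\beta=\beta(0,1)\to0$, we have for each fixed $R$ and $k$ large
$$\beta(x,r)\le3\beta\max(r^{1/2},r^{-1/2})\quad\mbox{for }x\in\Gamma\cap B_R,\ r\le R.$$
Sum (\ref{chain}) over dyadic scales and use (\ref{tilt}). For $R\ge1$, $x\in\Gamma\cap B_R$ and $y\in M_j\cap B_R$ we obtain
\begin{equation}\label{bounds}
\begin{gathered}
|y\cdot\nu_j|\le C\beta R^{3/2},\qquad |(y-x)\cdot\nu_j|\le C_R\beta|y-x|^{1/2},\\
|n(y)-\nu_j|\le C_R\beta\dist(y,\Gamma)^{-1/2}.
\end{gathered}
\end{equation}

Write the limiting half planes as $\{\rho m_j+te_3:\rho>0\}$, with $\sum\sigma_jm_j=0$. Away from the spine, $M_j$ is the graph of a function $h_j$. Along a subsequence $h_j/\beta$ converges to a harmonic function $f_j(\rho,t)$. By (\ref{bounds}), $f_j$ grows at most like $R^{3/2}$, is continuous up to $\rho=0$, vanishes at the origin, and satisfies $|\nabla f_j|\le C_R\rho^{-1/2}$. The second bound in (\ref{bounds}) also shows that
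\begin{equation}\label{unif}
y_k\cdot\nu_j/\beta\to f_j(y)\quad\mbox{whenever }y_k\in M_j,\ y_k\to y,
\end{equation}
including when $y$ is on the spine. Taking $y_k\in\Gamma$, we get $\sum\sigma_jf_j=0$ for $\rho=0$.

For the other boundary condition, let $e\perp e_3$ and $\zeta\in C_c^\infty(\R)$. Apply stationarity to a compactly supported field equal to $\zeta(t)e$ near the spine. Near the spine its tangential divergence is $-\zeta'(e\cdot n)(e_3\cdot n)$.

By (\ref{bounds}), for $\beta^{3/2}\le s\le1$ the set $\Gamma\cap B_R$ is covered by $C_R/s$ balls of radius $s$. So the energy of its $s$-neighborhood is at most $C_Rs$. By the last bound in (\ref{bounds}), the part of $M$ outside the three graphs over $\{\rho\ge s\}$ then contributes $O(\beta\sqrt s+\beta^{3/2})$ to the first variation.

On the graphs we use the divergence theorem. For fixed $s$, their outer conormals along $\rho=s$ are $-m_j-\partial_\rho h_j\,\nu_j+O(\beta^2)$. Divide by $\beta$ and let $k\to\infty$. For $g_e=\sum\sigma_j(e\cdot\nu_j)f_j$ we get
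$$\int\zeta(t)\,\partial_\rho g_e(s,t)\,dt=O(\sqrt s).$$

Thus $\sum\sigma_jf_j$ extends harmonically by odd reflection, and each $g_e$ by even reflection. By the growth bound, the first is a multiple of $\rho$ and the $g_e$ are multiples of $t$. These functions determine $(f_j)$, which therefore lies in a three-dimensional space. The infinitesimal rotations fill this space, so $f_j(y)=(\omega\times y)\cdot\nu_j$ for some $\omega$. Rotating $\nu$ by $\beta\omega$ and using (\ref{unif}), we find $\beta(0,1)=o(\beta)$. This is absurd, and the claim follows.

\emph{Step 3: conclusion.} Letting $\delta\to0$ gives $\beta(x,r)\le Cr^{1/2}$ for $x\in\Gamma\cap B_{3/4}$. By (\ref{tilt}) and (\ref{chain}), $n$ extends to a $C^{1/2}$ function on each $M_j$. Moreover $\Gamma$ is a $C^{1,1/2}$ graph over the spine, with no gaps by Lemma \ref{sperner}. In every ball centered on $\Gamma$, the set $M_j$ is a single graph outside a thin tube. Hence $M_j$ is a graph over the region on one side of the projection of $\Gamma$. The bounds are uniform in $k$, which gives the $C^1$ convergence.
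\end{proof}

\begin{cor}\label{structure}
Let $u$ be minimal. Outside a locally finite set $Z$, the set $M$ is locally a smooth surface or three surfaces meeting along a curve as in Proposition \ref{Yreg}.
\end{cor}

\begin{proof}
Suppose that exceptional points $z_k\ne z$ converge to $z$. Rescale about $z$ by $|z_k-z|$. In the limit, $z_k$ tends to a point $y\ne0$ of a minimal cone. By Lemma \ref{books}, the tangent cones at $y$ are planar or $\Y$ cones. So $z_k$ is not exceptional for $k$ large.
\end{proof}

The next corollary is Maxwell's classical construction of a reciprocal figure.

\begin{cor}\label{potential}
Let $u$ be a global minimizer whose sheets are all planar. Then there is a convex function $\varphi$ that is locally affine exactly outside $M$, and whose gradient jumps by $\sigma_{ij}\nu_{ij}$ across each sheet.
\end{cor}

\begin{proof}
Near a point outside $Z$, the partition is constant, planar or an exact $\Y$. So $\varphi$ exists locally, and it is unique up to an affine function. As $\R^3\setminus Z$ is simply connected, $\varphi$ exists on this set. It is convex on each segment that avoids $Z$, so it extends to a convex function on $\R^3$.
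\end{proof}

\section{The list of minimal cones}

Let $\bC$ be a minimal cone that is not invariant along a line. Its sheets are conical minimal surfaces, hence planar. The function $\varphi$ of Corollary \ref{potential}, with $\varphi(0)=0$, is the support function of a three-dimensional polytope $K$, and $\bC$ is dual to $K$. Three sheets meet along each singular ray, so the faces of $K$ are triangles.

In this section the indices refer to the vertices $v_i$ of $K$, and $\sigma_{ij}$ is the tension between their fluids (zero if these are equal). A diagonal is a segment $[v_i,v_j]$ that is not an edge of $K$.

Given heights $b=(b_i)$, let $P_b$ be the partition whose cell $i$ is the set where $\ell_i(x)=v_i\cdot x+b_i$ is largest. Let $F_{ij}(b)$ be the intersection of the closed cells $i$ and $j$. The partition $P_b$ is dual to the regular subdivision of $K$ with heights $b$ (see \cite{DRS}). In particular $F_{ij}(b)$ has positive area exactly when $[v_i,v_j]$ is an edge of the subdivision, and it is bounded when this edge is a diagonal.

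\begin{lem}\label{star}
For all heights $b$,
$$\sum_{\mathrm{diagonals}}\big(\sigma_{ij}-|v_i-v_j|\big)\,H^2(F_{ij}(b))\ge0.$$
\end{lem}

\begin{proof}
Let $\chi$ be $1$ in $B_R$, be $0$ outside $B_{R^2}$, and be affine in $\log|x|$ in between. Let $w$ be the partition whose cell $i$ is the set where $v_i\cdot x+\chi(x)b_i$ is largest. It agrees with $\bC$ outside $B_{R^2}$. Since $D_\bC=0$, minimality gives $D_w(\R^3)\ge0$.

For $R$ large, $D_w(B_R)$ is the sum in the statement. Outside $B_R$, the cells $i$ and $j$ can touch only when $[v_i,v_j]$ is an edge of $K$. Their interface then lies on a Lipschitz graph with normal parallel to $v_j-v_i+(b_j-b_i)\nabla\chi$. So the density of $D_w$ there is at most $C|\nabla\chi|^2$, and this region contributes $O(1/\log R)$. Let $R\to\infty$.
\end{proof}

\begin{lem}\label{stacked}
$K$ has a triangulation, with the same vertices, that uses no diagonal.
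\end{lem}

\begin{proof}
Take generic heights within $\e$ of $|v_i|^2/2$, so that the subdivision is a triangulation. Note that
$$2(\ell_i-\ell_j)(x)=|x+v_i|^2-|x+v_j|^2+O(\e).$$
Suppose that some diagonal is used, and let $[v_p,v_q]$ be the shortest one. In the plane $\{\ell_p=\ell_q\}$, the polygon $F_{pq}(b)$ is defined by the inequalities $\ell_r\le\ell_p$, where $v_pv_qv_r$ runs over the triangles of the triangulation.

Every point $m$ of this plane satisfies at least one of these inequalities. Otherwise, for $y\in F_{pq}(b)$, the half line from $y$ in the direction $y-m$ would stay in this bounded polygon. Choose $m$ within $O(\e)$ of $-(v_p+v_q)/2$. We obtain a triangle with $|v_r-(v_p+v_q)/2|^2\le|v_p-v_q|^2/4+O(\e)$, that is,
$$|v_r-v_p|^2+|v_r-v_q|^2\le|v_p-v_q|^2+O(\e).$$

For $\e$ small, $[v_r,v_p]$ and $[v_r,v_q]$ are shorter than $[v_p,v_q]$. So they are edges of $K$, and have length at least $1$. Hence $|v_p-v_q|^2\ge2-O(\e)>\kappa^2$. All the diagonals used are then longer than $\kappa$, which contradicts Lemma \ref{star}.
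\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
We saw in Section 1 that the listed cones are minimal. By Lemma \ref{books}, it remains to identify $K$. Take the triangulation of Lemma \ref{stacked}. The sides of each interior triangle are edges of $K$, so this triangle is the whole section of $K$ by its plane. If there is only one tetrahedron, $\bC$ is a $\T$ cone.

Otherwise consider two adjacent tetrahedra $pqra$ and $pqrc$; we now denote vertices by single letters. The segment $[a,c]$ crosses the triangle $pqr$. It cannot do so at a point of an edge of $K$. So there are positive weights such that
\begin{equation}\label{radon}
\lambda_pp+\lambda_qq+\lambda_rr=\lambda_aa+\lambda_cc,\qquad
\lambda_p+\lambda_q+\lambda_r=\lambda_a+\lambda_c=1.
\end{equation}

Let $-b_i$ be the sum of the distances from $v_i$ to the planes of the other interior triangles. The corresponding subdivision consists of the bipyramid $pqrac$ and the remaining tetrahedra. Raising the height of $a$ slightly cuts the bipyramid into three tetrahedra around $[a,c]$. This is then the only diagonal used, and Lemma \ref{star} gives
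\begin{equation}\label{apex}
|a-c|\le\sigma_{ac}\le\kappa.
\end{equation}

Let $x,x'$ range over $\{p,q,r\}$ and $y$ over $\{a,c\}$. Expanding squares with (\ref{radon}) gives Sch\"utte's bound
$$1\le\sum_{x,y}\lambda_x\lambda_y|x-y|^2
=\sum_{\{x,x'\}}\lambda_x\lambda_{x'}|x-x'|^2+\lambda_a\lambda_c|a-c|^2
\le\Big(\frac13+\frac14\Big)\kappa^2.$$
So $\kappa\ge\sqrt{12/7}$.

It remains to exclude a third tetrahedron. Let $g(x)=(x-r)\cdot(a-r)/|a-r|^2$, so that $g(r)=0$ and $g(a)=1$. The edges of $K$ have lengths in $[1,\sqrt2)$, so the triangles $rap$ and $raq$ are acute, and $g(p),g(q)<1$. By (\ref{apex}) the angle of $arc$ at $r$ is acute, so $g(c)>0$. Applying $g$ to (\ref{radon}) gives $\lambda_a<1-\lambda_r$, that is, $\lambda_r<\lambda_c$.

Now let $f$ be an affine function that vanishes on the edge $[p,q]$ and is positive on the rest of $K$. By (\ref{radon}), $\lambda_rf(r)>\lambda_cf(c)$. Hence $f(r)>f(c)$.

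If there were three or more tetrahedra, one of them would have two neighbors. We could name these three $pqar$, $pqrc$ and $pqcd$. The first pair gives $f(r)>f(c)$, and the second gives $f(c)>f(r)$. So $K$ is a bipyramid, and (\ref{apex}) completes the proof.
\end{proof}

\section{Existence of a point of full density}

As in \cite{Da,Li}, the Bernstein theorem is reduced to finding a point whose density equals the density at infinity.

\begin{proof}[Proof of Theorem \ref{bern}]
Let $\bC$ be a blow-in limit of $u$, and let $S$ be its set of fluids. By Theorem \ref{cones}, $\bC$ is dual to a simplex, so $S$ has at most four elements. Since $\sqrt{12/7}<4/3$, Lemma \ref{infil} applies in arbitrarily large balls. So $u$ takes its values in $S$.

By Lemma \ref{sperner} there is a point $x$ near which all the fluids of $S$ are present. By Lemma \ref{infil} again, they are all present in any tangent cone at $x$. By Theorem \ref{cones} this cone is dual to a simplex with the same edge lengths as that of $\bC$, so it has the same density as $\bC$. Thus $\theta(x,r)$ is constant, and $u$ is a cone centered at $x$.
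\end{proof}

\part{Curved global minimizers}

\section{Introduction}

In this part $N=5$ and $\kappa<\sqrt2$. We suppose that there is a bipyramid $K$, with equator $v_1v_2v_3$ and apexes $v_4,v_5$, whose nine edges have lengths $\sigma_{ij}$, and that
\begin{equation}\label{eta}
\sigma_{45}=|v_4-v_5|+\eta,\qquad\eta>0.
\end{equation}
Let $\Pi$ be the dual cone, which is minimal. The measure $D_u$ of (\ref{deficit}) is nonnegative for every $u$. On the interface of an edge $[v_i,v_j]$, its density is $\frac12\sigma_{ij}|\nu_{ij}-n_{ij}|^2$, where $n_{ij}=(v_j-v_i)/\sigma_{ij}$.

Write $\sum_{i\le3}\lambda_iv_i=\lambda_4v_4+\lambda_5v_5$ as in (\ref{radon}), and set
$$t(b)=\lambda_4b_4+\lambda_5b_5-\lambda_1b_1-\lambda_2b_2-\lambda_3b_3.$$
Let $P^t_x$ be the translate by $x$ of the partition with heights $(0,0,0,t,t)$. Then $P_b=P^{t(b)}_x$ for a point $x$ that depends linearly on $b$.

For $t<0$ the fluids $4$ and $5$ are pulled apart. The partition $P^t_x$ then has two $\T$ points and $D=0$, so it is minimal. For $t>0$ these fluids are pushed together and meet along a triangle, and
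\begin{equation}\label{cost}
D_{P^t_x}(\R^3)\le C\eta t^2.
\end{equation}
Here and below, $C$ depends only on $K$, and is locally uniform in $K$. We shall prove the following.

\begin{pro}\label{example}
There is $\eta_0>0$, locally uniform in $K$, such that for $0<\eta<\eta_0$ there is a global minimizer that has $\Pi$ as a blow-in limit and has a non-planar sheet.
\end{pro}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $\sqrt{12/7}<\kappa<\sqrt2$. Give length $\kappa$ to the three edges of the equator, and length $1$ to the six others. Then $|v_4-v_5|=2\sqrt{1-\kappa^2/3}$ lies strictly between $1$ and $\kappa$. For small $\eta$ the ratio of the tensions is $\kappa$, and Proposition \ref{example} applies. It also applies to nearby tensions, since $K$ depends continuously on its edge lengths.

For $\kappa\ge\sqrt2$, take one of these examples and add a sixth fluid, at tension $\kappa$ from all the others. The example remains minimal, because replacing fluid $6$ by fluid $1$ in a competitor does not increase its energy.
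\end{proof}

\begin{rem}\label{critical}
For $\kappa=\sqrt{12/7}$ the same bipyramid has $|v_4-v_5|=\kappa$. With $\sigma_{45}=\kappa$, every $P^t_x$ is minimal, and it is not a cone when $t\ne0$.
\end{rem}

We first identify the flat minimizers that the construction must avoid.

\begin{lem}\label{flat}
1) If $D_u$ vanishes in a ball, then there $u=P_b$ for some heights $b_i\in[-\infty,\infty)$.

2) A global minimizer with planar sheets that has $\Pi$ as a blow-in limit is some $P_b$ with $t(b)\le0$.
\end{lem}

\begin{proof}
1) The derivative of the map $x\mapsto v_{u(x)}$ is the measure $\sum\sigma_{ij}\nu_{ij}\otimes\nu_{ij}\,H^2$, which is symmetric and nonnegative. So this map is the gradient of a convex function whose slopes are among the $v_i$.

2) Take $\varphi$ from Corollary \ref{potential}. It is convex and $\Delta\varphi=\mu_u$ has quadratic growth, so $\varphi$ is Lipschitz. The limit of $\varphi(rx)/r$ has Laplacian $\mu_\Pi$. After we add a linear function to $\varphi$, this limit is the support function of $K$. Then $\nabla\varphi\in K$.

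Let $w$ be the gradient on a chamber $\Omega$, which is convex. Let $o$ and $\rho<1$ be the center and the radius in (\ref{jung}). The gradient $w'$ on an adjacent chamber satisfies $|w'-w|\ge1$, so
$$2(w'-w)\cdot(w-o)=|w'-o|^2-|w-o|^2-|w'-w|^2\le\rho^2-1<0.$$
The vectors $w'-w$ are the outer normals of the faces of $\Omega$. Hence $\Omega$ contains a half line in every direction close to $w-o$. So the support function of $K$ equals $w\cdot x$ on an open set. This means that $w$ is a vertex $v_i$, and that $\Omega$ is filled with fluid $i$.

Thus $u=P_b$. By (\ref{eta}) the jump $v_5-v_4$ does not have length $\sigma_{45}$, so the fluids $4$ and $5$ have no interface. Hence $t(b)\le0$.
\end{proof}

\section{A push persists at smaller scales}

For each edge $[v_i,v_j]$, let $\Pi_{ij}$ be the corresponding sector of $\Pi$, and $m_{ij}$ its unit bisector. Let $Q_{ij}$ be the solid cylinder with center $m_{ij}/2$, axis parallel to $n_{ij}$, radius $c$ and height $2c$. We fix $c\le1/100$ so small that $Q_{ij}+[0,1]m_{ij}$ is at positive distance from the three other chambers of $\Pi$.

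For the eighteen ordered pairs $(i,j)$, we measure the position of the interface by
$$a_{ij}(u;x,r)=\frac{|E_i\cap(x+rQ_{ij})|}{\pi c^2r^2}.$$
When $|x|+|b|$ is small compared with $r$,
\begin{equation}\label{means}
a_{ij}(P_b;x,r)=cr-n_{ij}\cdot x+(b_i-b_j)/\sigma_{ij}.
\end{equation}

\begin{defn}\label{pushed}
Let $\Lambda,q>0$ be constants. We say that $u$ is pushed by $t>0$ in $B(x,r)$ if $u$ is minimal in this ball and
$$D_u(B(x,r))\le q^2t^2,\qquad|a_{ij}(u;x,r)-a_{ij}(P^t_x;x,r)|\le\Lambda qt\quad\mbox{for all }(i,j).$$
\end{defn}

The definition is invariant under dilations, if $t$ is scaled like a length.

\begin{lem}\label{step}
There is $\Lambda=\Lambda(K)$ such that the following holds for $q\le q_0(K)$ and $\eta\le\eta_0(K,q)$. There is $\delta>0$ such that if $u$ is pushed by $t\le\delta r$ in $B(x,r)$, then $u$ is pushed by some $t'$ in some ball $B(x',r/4)$, with
$$|x'-x|+|t'-t|\le t/10.$$
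The constants $\Lambda,q_0,\eta_0$ are locally uniform in $K$.
\end{lem}

\begin{proof}
We may suppose that $B(x,r)=B_1$. Put
$$A=\{1/20<|y|<9/10\},\qquad A'=\{1/3<|y|<9/10\}.$$

\emph{Step 1: a parametrization.} As $\delta\to0$, any limit of such partitions has $D=0$ in $B_1$. In the limit, the fluids $i$ and $j$ each fill half of $Q_{ij}$. By Lemma \ref{flat}, all the heights of the limit are equal, so the limit is $\Pi$.

By Proposition \ref{Yreg}, the sheets converge in $C^1$ near $\overline A$, up to the $\Y$ curves. So for small $\delta$ there is a map $\Phi=\mathrm{id}+X$ of $\R^3$ such that $u\circ\Phi=\Pi$ on $A$, with $\sup|X|+\mathrm{Lip}(X)$ as small as we wish.

On $\Pi_{ij}\cap A$ define $g_{ij}=X\cdot(v_j-v_i)$. This is $\sigma_{ij}$ times the height of the sheet above the plane of $\Pi_{ij}$. Since $\mathrm{Lip}(X)$ is small, for every Borel set $G\subset A$,
\begin{equation}\label{dirichlet}
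C^{-1}D_u(\Phi(G))\le\sum\int_{\Pi_{ij}\cap G}|\nabla g_{ij}|^2\le CD_u(\Phi(G)).
\end{equation}

\emph{Step 2: new heights.} Let $d=D_u(\Phi(A'))$. Along the ray dual to a face $v_iv_jv_k$ of $K$, we have $g_{ij}+g_{jk}+g_{ki}=0$. By the Poincar\'e and trace inequalities, the averages of the $g_{ij}$ over $\Pi_{ij}\cap A'$ satisfy the same relations up to $C\sqrt d$. Since $\partial K$ is simply connected, the exact solutions of these linear relations are the differences $b_i-b_j$. So there are heights $b$, which are small when $\delta$ is small, such that
\begin{equation}\label{poincare}
\begin{gathered}
\|g_{ij}-(b_i-b_j)\|^2_{W^{1,2}(\Pi_{ij}\cap A')}\le Cd,\\
\|g_{ij}-(b_i-b_j)\|_{L^2(\Pi_{ij}\cap A)}\le Cqt.
\end{gathered}
\end{equation}

Write $P_b=P^{t'}_{x'}$. By (\ref{poincare}), $|a_{ij}(u;0,1)-a_{ij}(P_b;0,1)|\le Cqt$. With (\ref{means}) and Definition \ref{pushed}, this gives
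$$|x'|+|t'-t|\le C(1+\Lambda)qt.$$
The cylinders $x'+Q_{ij}/4$ lie well inside $A$. So (\ref{poincare}) also gives
$$|a_{ij}(u;x',1/4)-a_{ij}(P^{t'}_{x'};x',1/4)|\le C_1qt,$$
where $C_1$ depends only on $K$. Choose $\Lambda=2C_1$, and then $q$ so small that $C(1+\Lambda)q\le1/10$. This proves the bound on $x',t'$ and the second condition of Definition \ref{pushed}.

\emph{Step 3: the energy.} Near each singular ray of $\Pi$, the partition $P_b$ is a small translate of $\Pi$. Gluing these translations, we get a field $X_b$, small in Lipschitz norm, such that $P_b\circ(\mathrm{id}+X_b)=\Pi$ on $A'$. It satisfies $X_b\cdot(v_j-v_i)=b_i-b_j$ on $\Pi_{ij}\cap A'$.

Let $\chi$ be a fixed cutoff, equal to $0$ in $B_{1/2}$ and to $1$ outside $B_{4/5}$. Let $\Psi=\mathrm{id}+\chi X+(1-\chi)X_b$, which is bi-Lipschitz. Define a competitor $w$ to be $P_b$ in $\Psi(\overline B_{1/3})$, to be $\Pi\circ\Psi^{-1}$ in $\Psi(A')$, and to be $u$ elsewhere. The estimate (\ref{dirichlet}) holds for $w$ and $\Psi$ too. By minimality, (\ref{cost}) and (\ref{poincare}),
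$$D_u(\Phi(B_{9/10}))\le D_w(\Phi(B_{9/10}))\le C_2(\eta t'^2+d),$$
where $C_2>1$ depends only on $K$. Now $d=D_u(\Phi(B_{9/10}))-D_u(\Phi(\overline B_{1/3}))$, and $B(x',1/4)\subset\Phi(B_{1/3})$. Filling the hole, we get
$$D_u(B(x',1/4))\le(1-C_2^{-1})\,q^2t^2+\eta t'^2.$$
Since $t'/t=1+O(q)$, the right side is at most $q^2t'^2$ when $q$ is small and $\eta\le q^2/(2C_2)$.
\end{proof}

\section{The example}

The iteration is started by solving a Dirichlet problem.

\begin{lem}\label{start}
If $\eta\le\eta_0(K,q)$ is small enough, then for every small $t>0$ there is a partition that is pushed by $t$ in $B_1$.
\end{lem}

\begin{proof}
Let $u$ minimize the energy in $B_3$ among the partitions equal to $P^t_0$ outside $\overline B_1$. By (\ref{cost}), $D_u(B_3)\le C\eta t^2$. In particular $\mu_u(B_3)\le C$, and by Lemma \ref{flat}, $u\to\Pi$ as $t\to0$.

For small $t$, only the fluids $i$ and $j$ are present in $Q_{ij}+[0,1]m_{ij}$. Indeed the proof of Lemma \ref{infil} applies there, even in balls that cross $\partial B_1$. It only modifies the other fluids, and in these balls they lie in $\overline B_1$.

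Since $m_{ij}\perp n_{ij}$, the volumes of $E_i$ in $Q_{ij}$ and in $Q_{ij}+m_{ij}$ differ by at most
$$C\int_{\partial^*E_i\cap\partial^*E_j\cap B_3}|\nu_{ij}-n_{ij}|\,dH^2\le CD_u(B_3)^{1/2}\le C\sqrt\eta\,t.$$
In $Q_{ij}+m_{ij}$ we have $u=P^t_0$, and for $P^t_0$ the two volumes are equal. Both conditions of Definition \ref{pushed} follow when $\eta$ is small compared with $q^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{example}]
Fix $\Lambda$, a small $q$, $\eta$ and $\delta$ as in Lemmas \ref{step} and \ref{start}. Start from the partition of Lemma \ref{start}, and apply Lemma \ref{step} as long as possible. The partition is pushed by $t_k$ in $B(x_k,4^{-k})$, where
$$|x_{k+1}-x_k|+|t_{k+1}-t_k|\le t_k/10.$$
At each step, $4^kt_k$ is multiplied by a factor between $3.6$ and $4.4$. So there is a first $k$ with $4^kt_k>\delta$. For this $k$ we have $4^kt_k\le5\delta$, and $k\to\infty$ as $t\to0$.

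Rescale $B(x_k,4^{-k})$ to the unit ball and let $t\to0$. A subsequence converges to a global minimizer $u$. The conditions of Definition \ref{pushed} pass to the limit. So for every $l\ge0$, $u$ is pushed by some $s_l$ in some ball $B(y_l,4^l)$, with
$$\delta\,(10/11)^l\le s_l\le5\delta\,(10/9)^l,\qquad|y_l|\le C\delta\,(10/9)^l.$$
In particular $s_l+|y_l|=o(4^l)$. As in Step 1 of Lemma \ref{step}, the blow-in limit along the radii $4^l$ is $\Pi$.

Suppose that all the sheets of $u$ are planar. By Lemma \ref{flat}, $u=P_b$ with $t(b)\le0$. For $l$ large, (\ref{means}) applies in $B(y_l,4^l)$ to both $P_b$ and $P^{s_l}_{y_l}$. By Definition \ref{pushed}, their heights agree up to an additive constant and an error $C\Lambda qs_l$. Therefore
$$|t(b)-s_l|\le C\Lambda qs_l\le s_l/2,$$
provided that $q$ was chosen small enough in terms of $K$. Then $t(b)\ge s_l/2>0$, a contradiction. So $u$ has a non-planar sheet.
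\end{proof}

\end{document}
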